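# Spectra of one-frequency quasiperiodic operators are computable in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The projection method approximates an analytic quasiperiodic function to accuracy ε at a cost polynomial in log(1/ε). For the spectrum of a quasiperiodic operator, the known general methods with error control cost a power of 1/ε. We close this exponential gap for one-frequency operators. The distance from a given energy to the spectrum, and the density of states, can be computed in time polynomial in log(1/ε), for every frequency and every coupling. This covers the critical almost Mathieu operator and Schrödinger operators with two incommensurate periods. For lattice operators, any prescribed eigenvalue of an N-site section can be computed in time polynomial in log(N/ε). With one more frequency, the lattice problem is NP-hard.

## 1. Introduction

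### 1.1 Previous results

Jiang, Li and Zhang [1] ask how quasiperiodic systems can be computed accurately and efficiently. They prove that the projection method converges at a rate set by the smoothness of the periodic parent function. Their test case is the Schrödinger equation with potential $2\cos x+2\cos\sqrt5x$. The method is now widely applied to spectral problems; see [2] and its references. There the analysis of [1] does not apply, because eigenfunctions need not have smooth parents. Plane-wave truncations can also produce spurious eigenvalues [3].

The best general guarantees for spectra are algebraic.

* A supercell of length $q$, where $q$ is a continued fraction denominator, gives error $O(1/q)$. This is due to Avron, van Mouche and Simon [4] on the lattice, and to Davies and Thalhammer [3] for differential operators.
* The spectrum of a $q$-periodic Jacobi operator can be found in $O(q^2)$ operations [5]. Colbrook, Embree and Fillman [6] base their rigorous almost Mathieu computations on such supercells.
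* Methods based on finite patches [7, 8] have errors that decay algebraically in the patch size.

Thus $n$ correct bits cost $2^{\Omega(n)}$ operations with these methods. Short exact recursions exist for Sturmian potentials [9], but they rely on the potential being piecewise constant. The fast cocycle iteration of [10] has to resolve the iterates on the whole torus. We know of no earlier polynomial bound in $n$, even for the critical almost Mathieu operator with golden frequency.

### 1.2 Results

Let $\mathbb T=\mathbb R/\mathbb Z$. We consider the lattice operators

$$(H_\theta\psi)_j=W(\theta+j\alpha)\psi_{j+1}+W(\theta+(j-1)\alpha)^*\psi_{j-1}+V(\theta+j\alpha)\psi_j \tag{L}$$

on $\ell^2(\mathbb Z;\mathbb C^m)$. Here $V=V^*$ and $W$ are matrix trigonometric polynomials on $\mathbb T$, and $W$ may be singular. We also consider

$$H_\theta=-\frac{d^2}{dx^2}+V(x,\theta+\alpha x) \tag{C}$$

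on $L^2(\mathbb R)$, where $V$ is a real trigonometric polynomial on $\mathbb T^2$. Class (L) contains the Harper–Hofstadter model, strips, and finite-range hopping. Class (C) contains the test operator of [1], after rescaling.

Put $\Sigma=\bigcup_\theta\sigma(H_\theta)$. For irrational $\alpha$ this is the spectrum of each $H_\theta$. The density of states is

$$\nu(I)=\int_{\mathbb T}\operatorname{tr}\big(\chi\,1_I(H_\theta)\,\chi\big)\,d\theta,\qquad \mathcal N(E)=\nu((-\infty,E]),$$

where $\chi$ projects onto site $0$ in (L) and onto $[0,1]$ in (C).

**Input.** Time means bit operations. Polynomials are given by full lists of coefficients in $\mathbb Q(i)$; we call such numbers rational. The real numbers $\alpha,\theta$ are given by binary digits, which the algorithm reads as needed. The input size is the bit length of the rational data. In case (C) we add $|E|+|\alpha|+\sum_k|\hat V_k|$ to it.

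**Theorem 1.** *Fix $m$. There is a deterministic algorithm that takes an operator (L) or (C), a rational energy $E$ and $\varepsilon=2^{-n}$, runs in time polynomial in $n$ and the input size, and computes:*

*(a) $\operatorname{dist}(E,\Sigma)$, with error at most $\varepsilon$;*

*(b) a number $y$ with $\mathcal N(E-\varepsilon)-\varepsilon\le y\le\mathcal N(E+\varepsilon)+\varepsilon$.*

*In case (L), given also $\theta$ and integers $N,j$ in binary, it computes with error at most $\varepsilon$:*

*(c) the $j$-th eigenvalue of the restriction $H_\theta^N$ of $H_\theta$ to $\{0,\dots,N-1\}$;*

*(d) the $(0,0)$ block of $(H_\theta-E-i\varepsilon)^{-1}$.*

There is no hypothesis on the arithmetic of $\alpha$, the Lyapunov exponent or the spectral type.

The theorem extends to analytic coefficients whose Fourier coefficients are computable in polynomial time and decay at a known exponential rate. Indeed, truncation at degree $O(n)$ and rounding change $H_\theta$ by at most $\varepsilon^4$ in norm.

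In case (L), bisect an interval containing $\Sigma$ and use (a) to discard the pieces far from $\Sigma$. This gives a list of points within Hausdorff distance $\varepsilon$ of $\Sigma$. The cost is $\operatorname{poly}(n)$ times the $\varepsilon$-covering number of $\Sigma$. That number is a lower bound for the length of any such list, so the cost is optimal up to the factor $\operatorname{poly}(n)$.

Unless P = NP, the restriction to one frequency cannot be removed.

**Theorem 2.** *Consider (L) with $\theta\in\mathbb T^2$, $\alpha=(2^{1/3},4^{1/3})$, $m=3$ and $W=\operatorname{diag}(-1,0,0)$. Given $V$ of degree at most $8$ in each variable, and $n$ in unary, it is NP-hard to approximate $\min\Sigma$ within $2^{-n}$.*

The degree of the polynomial in Theorem 1 depends on $m$. We have not optimized it or implemented the algorithm. In Theorem 2, $V$ is part of the input, and the case $m=1$ remains open.

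### 1.3 Method and conventions

We multiply exponentially many transfer matrices by running Euclid's algorithm on $\alpha$. Two ingredients make this possible.

1. A noncommutative Denjoy–Koksma inequality (Proposition 5) shows that the renormalized matrices are determined, to high *relative* accuracy, by polynomials of low degree.
2. An algorithmic WKB lemma (Lemma 7), uniform through turning points of any order, handles a partial quotient $a$ in time polynomial in $\log a$.

Renormalization of cocycles is a standard theoretical tool [11, 12]. Hiary [13] combined Euclid's algorithm with asymptotic summation to compute theta sums. Lemma 7 adapts the classical shearing and splitting of linear systems [14]; see [15] for WKB theory of recurrences.

Finite matrices carry the Hilbert–Schmidt norm, and Hamiltonians and resolvents the operator norm. Constants $C,c>0$ depend only on the fixed matrix dimension. "poly" denotes a quantity bounded by a polynomial in $n$ and the input size. To compute $X$ to relative error $\gamma$ means to output an integer $e$ and a rational matrix $Y$ with $\|2^eY-X\|\le\gamma\|X\|$.

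We use the polynomial-time computability of elementary functions [16]. We also use the following fact, proved by clearing denominators.

**(★)** If a rational function of polynomial size is finite and nonzero at an integer of polynomial length, its modulus there lies between $2^{-\mathrm{poly}}$ and $2^{\mathrm{poly}}$.

## 2. Products with bounded loss

A sequence of nonzero $s\times s$ matrices $B_1,\dots,B_N$ has *loss at most $K$* if

$$\|B_k\cdots B_{j+1}\|\,\|B_j\cdots B_i\|\le e^K\|B_k\cdots B_i\|\qquad(i\le j<k).$$

This property is preserved by rescaling factors and by grouping consecutive factors. We always take $K\ge1$.

For $A:\mathbb T\to\mathbb C^{s\times s}$ put

$$A_N(\theta)=A(\theta+(N-1)\alpha)\cdots A(\theta),\qquad u_N=\log\|A_N\|\quad(N\ge1),$$

and set $A_0=I$, $u_0=0$. Call $(\alpha,A)$ *$(K,N)$-stable* if, for every real $\theta$, we have $e^{-K}\le\|A(\theta)\|\le e^K$ and the factors of $A_N(\theta)$ have loss at most $K$.

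**Theorem 3.** *Fix $s$. Let $A$ be a trigonometric polynomial with rational coefficients, let $\alpha,\theta_0\in\mathbb Q$, and suppose $(\alpha,A)$ is $(K,2N)$-stable for a given $K$. Then $A_N(\theta_0)$ can be computed to relative error $2^{-n}$ in time polynomial in $n$, $K$, $\log N$ and the size of $A,\alpha,\theta_0$.*

The proof occupies Sections 2–4.

**Lemma 4.** *Suppose $(B_j)_{j\le N}$ has loss at most $K$, $\|\tilde B_j-B_j\|\le\gamma\|B_j\|$, and $8N\gamma e^{2K}\le1$. Then every product of consecutive $\tilde B_j$ approximates the corresponding product of the $B_j$ to relative error $2N\gamma e^{2K}$. Moreover $(\tilde B_j)$ has loss at most $K+1$.*

*Proof.* Expand the product in the errors $\tilde B_j-B_j$. A term with $r$ errors cuts the product in at most $2r$ places, so its relative size is at most $(\gamma e^{2K})^r$. The total is at most $(1+\gamma e^{2K})^N-1\le2N\gamma e^{2K}\le\frac14$. The last claim follows from $(5/4)^2(4/3)<e$. ∎

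**Proposition 5.** *Let $A$ be a trigonometric polynomial of degree at most $D\ge1$. Suppose $|\alpha-p/q|\le q^{-2}$, $\gcd(p,q)=1$, and $(\alpha,A)$ is $(K,2q)$-stable. Then*

$$\max u_q-\min u_q\le C\,\Theta\log(2q),\qquad\text{where }\ \Theta=D\big(K+\log(2Dq)\big).$$

*Proof.* We first bound the total variation on $\mathbb T$:

$$\operatorname{Var}u_a\le C\Theta a\qquad(1\le a\le q). \tag{1}$$

For real $\theta$ and $|y|\le1/D$, the Fourier expansion gives $\|A(\theta+iy)-A(\theta)\|\le CD^2e^{2K}|y|\,\|A(\theta)\|$. Put $\rho=c/(qD^2e^{4K})$. By Lemma 4, $A_a(\theta\pm iy)$ approximates $A_a(\theta)$ to relative error $\frac14$ when $|y|\le\rho$. So the trigonometric polynomial

$$f(\zeta)=\operatorname{tr}\big(A_a(\zeta)A_a(\bar\zeta)^*\big)$$

satisfies $|f(\theta+iy)-f(\theta)|\le\frac9{16}f(\theta)$, and has no zero in this strip.

As a Laurent polynomial in $e^{2\pi i\zeta}$, $f$ has at most $4aD$ nonzero roots $w$, all with $|\log|w||\ge2\pi\rho$. For each of them,

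$$\operatorname{Var}\log|e^{2\pi i\theta}-w|=2\log\frac{1+|w|}{|1-|w||}\le C\log\frac1\rho.$$

Since $u_a=\frac12\log f$ on $\mathbb T$, this proves (1).

Let $\delta=q\alpha-p$, so $|\delta|\le1/q$. The points $\theta+b\alpha$, $0\le b<q$, lie within $1/q$ of the equally spaced points $\theta+bp/q$. Hence arcs of length $O(1/q)$ around them have bounded overlap. For any continuous $h$ of bounded variation this gives

$$\sum_{b<q}|h(\theta+b\alpha+\delta)-h(\theta+b\alpha)|\le C\operatorname{Var}h,\qquad\Big|\sum_{b<q}h(\theta+b\alpha)-q\!\int h\Big|\le C\operatorname{Var}h. \tag{2}$$

Splitting $A_{q+b}(\theta)$ after $q$ factors, and then after $b$ factors, gives

$$|u_q(\theta+b\alpha)-u_q(\theta)|\le|u_b(\theta+\delta)-u_b(\theta)|+K. \tag{3}$$

Write $b=\sum_j\epsilon_j2^j$ in binary and put $b_j=b\bmod2^j$. Splitting off the short blocks first gives

$$u_b(\theta)=\sum_j\epsilon_ju_{2^j}(\theta+b_j\alpha)+O(K\log2q).$$

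For $2^j\le q$, each residue modulo $2^j$ occurs at most $2q/2^j$ times among $0\le b<q$. By (1) and the first bound in (2),

$$\frac1q\sum_{b<q}|u_b(\theta+\delta)-u_b(\theta)|\le C\sum_{2^j\le q}2^{-j}\operatorname{Var}u_{2^j}+CK\log2q\le C\Theta\log2q.$$

By (3), $u_q(\theta)$ is therefore within $C\Theta\log2q$ of $q^{-1}\sum_{b<q}u_q(\theta+b\alpha)$. By (1) and the second bound in (2), this average is within $C\Theta$ of $\int u_q$. ∎

## 3. Products of polynomial matrices

In this section, intervals are intervals of integers with endpoints given in binary. For $J=\{t_0,\dots,t_0+|J|-1\}$ put $J^+=J\cup\{t_0+|J|\}$ and

$$\|f\|_J=\sum_k\|f_k\|\,(2|J|)^k\qquad\text{for }f=\sum_kf_k(t-t_0)^k.$$

This norm is submultiplicative, bounds $f$ on $J^+$, and does not increase on passing to a subinterval. If $\Pi_d$ keeps the terms of degree less than $d$, then

$$\|(f-\Pi_df)(t)\|\le2^{-d}\|f\|_J\qquad(t\in J^+). \tag{4}$$

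**Lemma 6.** *Fix $\delta\in(0,\frac12]$. Given an interval and a list of nonzero scalar rational functions, one can partition the interval in polynomial time so that, on each piece $J$ with more than one point, every function $f$ in the list is finite and nonzero at $t_0$ and satisfies $\|f/f(t_0)-1\|_J\le\delta$.*

*Proof.* It suffices to treat the numerators and denominators, with $\delta/4$ in place of $\delta$. Let $k$ be the sum of their degrees. Bisect each piece until it is a singleton or the inequalities are verified from the Taylor coefficients. By factorization, they hold with a factor two to spare if all roots are at distance at least $Ck|J|/\delta$ from $t_0$. So only $O(k^2/\delta)$ pieces are bisected in each generation. The number of generations is logarithmic in the length of the interval. ∎

**Lemma 7.** *Fix $s$. Let $B(t)$ be an $s\times s$ matrix over $\mathbb Q(i)(t)$, finite on a given interval. In polynomial time one can partition the interval and find, for each piece $J$ with more than one point, matrices $P,\Lambda$ over $\mathbb Q(i)(t)$ such that $P$ is finite and invertible on $J^+$, $\Lambda$ is diagonal and finite on $J$, and*

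$$\|B(t)-P(t+1)\Lambda(t)P(t)^{-1}\|\le2^{-n}\qquad(t\in J).$$

*Proof.* We use induction on $s$; the case $s=1$ is trivial. Suppose that $B(t)=g(t)P(t+1)B'(t)P(t)^{-1}$ on $J$, where the scalar $g$ and the matrix $P$ have already been computed. By (★), it then suffices to treat $B'$, with $n$ increased by a polynomial amount. We use this reduction repeatedly. Write $\Delta f(t)=f(t+1)-f(t)$.

*Step 1: a cyclic vector.* Let $Y(t)$ have rows $e_1^TB(t+j-1)\cdots B(t)$, $0\le j<s$. If $\det Y\not\equiv0$, then $Y(t+1)B(t)Y(t)^{-1}$ is a companion matrix. We also want its trace $c_1(t)$ not to vanish identically.

Both conditions hold for a constant companion matrix $B_0$ of trace $1$. When $B$ is replaced by $B+\gamma B_0$, the expression

$$\det Y(t)\cdot\operatorname{tr}\big(Y(t+1)B(t)\operatorname{adj}Y(t)\big)$$

becomes a polynomial in $\gamma$ of degree at most $C$. By homogeneity, its leading coefficient is its value for $B_0$, which is $1$. So among $C+1$ rational values of $\gamma$ with $\|\gamma B_0\|\le2^{-n-1}$, one gives both conditions. Make this replacement.

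*Step 2: removing the trace.* The system is now equivalent to a scalar recurrence $y(t+s)=c_1(t)y(t+s-1)+\cdots$. Put $g(t)=c_1(t-s+1)/s$ and substitute $y=Gz$, where formally $G(t+1)=g(t)G(t)$. The recurrence becomes $z(t+s)=s\,z(t+s-1)+\cdots$. Equivalently,

$$\Delta^sz=b_2\Delta^{s-2}z+\dots+b_sz$$

with rational functions $b_j$. In matrix form this is the identity of rational functions

$$B(t)=g(t)P_0(t+1)\big(I+M_1(t)\big)P_0(t)^{-1},$$

where $M_1$ is the companion matrix with last row $(b_s,\dots,b_2,0)$ and

$$P_0(t)=Y(t)^{-1}\operatorname{diag}\big(1,\ g(t),\ g(t)g(t+1),\dots\big)\Big(\tbinom ij\Big)_{0\le i,j<s}.$$

Apply Lemma 6 to $g$, $\det P_0$, the nonzero entries of $P_0$ and the nonzero $b_j$. The constant $\delta=\delta(s)$ is chosen in Step 5. From now on, work on one piece $J$ with more than one point.

*Step 3: scaling.* Choose an integer power $\kappa$ of $2$ with

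$$\tfrac12\le\kappa^{-1}\max_j|b_j(t_0)|^{1/j}\le1.$$

If all $b_j\equiv0$, take $\kappa=1/|J|$ instead. Conjugation by $\operatorname{diag}(1,\kappa,\dots,\kappa^{s-1})$ turns $I+M_1$ into $I+\kappa M$, where $M$ is the companion matrix with last row $(b_s/\kappa^s,\dots,b_2/\kappa^2,0)$. Thus

$$\|M\|_J\le C,\qquad\|M-M(t_0)\|_J\le C\delta.$$

The conjugations in Steps 4 and 5, and their inverses, are bounded by $C$. They leave an error at most $C(1+\kappa)2^{-d}$. Choose a polynomially large $d$ that makes this error as small as required.

Let $C_1$ be a large constant. Whenever a piece has length at most $C_1d$, split it into singletons. On longer pieces, $\partial=d/dt$ has norm at most $d/(2|J|)$ on polynomials of degree at most $d$. Hence $\Delta=e^\partial-1$ has norm at most $d/|J|$ on that space.

*Step 4: the case $\kappa|J|\le C_1d$.* Split $J$ into $O(d)$ pieces, each of which is a singleton or has length at most $1/(C_1\kappa)$. It remains to treat a piece, again called $J$, with $|J|>C_1d$ and $\kappa|J|\le1/C_1$.

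On polynomials of degree less than $d$, the operator $\Delta$ has the right inverse

$$\Delta^{-1}=\int_{t_0}^t\circ\ \big(1+\partial/2!+\partial^2/3!+\cdots\big)^{-1},$$

of norm at most $4|J|$. For large $C_1$, the map $\mathcal TX=\Delta^{-1}\Pi_d[\kappa M(I+X)]$ sends the ball $\|X\|_J\le\frac12$ into the ball of radius $\frac14$, with Lipschitz constant at most $\frac12$. So $O(d)$ iterations, with rounding, give a polynomial $X$ in the ball with $\|X-\mathcal TX\|_J\le2^{-d}$. For $P=I+X$, (4) gives

$$\|P(t+1)-(I+\kappa M(t))P(t)\|\le C(1+\kappa)2^{-d}\qquad(t\in J).$$

This case is finished, with $\Lambda=I$.

*Step 5: the case $\kappa|J|>C_1d$ and $|J|>C_1d$.* Now $M(t_0)$ lies in a fixed compact set of companion matrices that have trace zero and are not nilpotent. Each such matrix has at least two distinct eigenvalues. So it is similar to a block diagonal matrix $M_0$ whose two blocks have disjoint spectra. The map $\operatorname{ad}X=M_0X-XM_0$ is then invertible on block off-diagonal matrices.

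By rational approximation and compactness, there is a finite list of rational triples $(T,M_0,\sigma)$, depending only on $s$, with $\sigma\ge\max(1,\|\operatorname{ad}^{-1}\|)$, one of which satisfies $\sigma\|T^{-1}M(t_0)T-M_0\|<1/200$. Select such a triple. If $\delta$ is small enough in terms of this list, then

$$\mathcal E=T^{-1}MT-M_0\qquad\text{satisfies}\qquad\sigma\|\mathcal E\|_J\le1/100.$$

Let the subscripts $\mathrm{diag}$ and $\mathrm{off}$ denote the block diagonal and block off-diagonal parts. For off-diagonal $X$ put

$$\Lambda_X=M_0+[\mathcal E(I+X)]_{\rm diag},$$

$$F(X)=-[\mathcal E(I+X)]_{\rm off}+X[\mathcal E(I+X)]_{\rm diag}+(\Delta X)(\kappa^{-1}I+\Lambda_X).$$

With $P=I+X$, direct multiplication gives

$$\big(I+\kappa(M_0+\mathcal E)\big)P(t)-P(t+1)(I+\kappa\Lambda_X)=\kappa\big(\operatorname{ad}X-F(X)\big). \tag{5}$$

Consider off-diagonal polynomials of degree less than $d$ with $\|X\|_J\le\frac12$. On this ball, the first two terms of $F$ together have norm and Lipschitz constant at most $3\|\mathcal E\|_J$. For the last term both are at most $C(1+\kappa^{-1})d/|J|\le C/C_1$. So for large $C_1$, the map $\mathcal T=\operatorname{ad}^{-1}\Pi_dF$ is a contraction as in Step 4. Compute an approximate fixed point in the same way. By (4), the right side of (5) is at most $C\kappa2^{-d}$ on $J$.

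We have reduced the problem to $I+\kappa\Lambda_X$, which has two diagonal blocks of size less than $s$. Apply the induction hypothesis to each block and take the common refinement of the two partitions. Each stage increases the number and size of the problems only polynomially, and the depth of the recursion is less than $s$. ∎

**Proposition 8.** *Fix $s$. Let $B(t)$ be a polynomial matrix with rational coefficients such that $B(0),\dots,B(a-1)$ has loss at most $K$. Then $B(a-1)\cdots B(0)$ can be computed to relative error $2^{-n}$ in time polynomial in $n$, $K$, $\log a$ and the size of $B$.*

*Proof.* First consider the product of a nonzero scalar rational function $f$ over an interval on which it is finite. Apply Lemma 6 with $\delta=\frac12$, and evaluate singletons exactly. On any other piece $J$ we have $\|\log(f/f(t_0))\|_J\le1$. By (4), this logarithm is within $2^{-d}$ of a polynomial of degree less than $d$. That polynomial can be summed exactly over $J$ by the formulas for sums of powers. Adding $|J|\log f(t_0)$ and exponentiating gives $\prod_Jf$ to any polynomial number of significant bits.

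Now apply Lemma 7 to $B$. By (★), $\|B(t)\|\ge2^{-\mathrm{poly}}$. So by Lemma 4, polynomial precision ensures that the approximating matrices have loss at most $K+1$ and that their product has relative error at most $2^{-n-2}$.

Over a piece $J=[u,v)$ with more than one point, their product telescopes to

$$P(v)\Big(\prod_{t\in J}\Lambda(t)\Big)P(u)^{-1}.$$

By (★), $P(u)^{\pm1}$ and $P(v)^{\pm1}$ have norm at most $2^{\mathrm{poly}}$. So the scalar case computes this matrix to any relative error $2^{-\mathrm{poly}}$. Multiply the polynomially many results, including the singletons, and apply Lemma 4 once more. ∎

## 4. Proof of Theorem 3

Assume $0\le\alpha<1$. Let $p_k/q_k$ be its convergents, with $q_{-1}=0$, $q_0=1$ and $q_{k+1}=a_{k+1}q_k+q_{k-1}$. Put $\delta_k=q_k\alpha-p_k$. Then $|\delta_k|\le1/q_{k+1}$, and $\delta_k=0$ at the last convergent.

Let $r=O(\log 2N)$ be the last index with $q_r\le N$. Define nested real intervals

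$$I_k=[\theta_0-\ell_k,\theta_0+\ell_k],\qquad\ell_k=\sum_{i=k}^r\frac1{q_i}\le\frac4{q_k}.$$

We have

$$A_{q_{k+1}}(\theta)=A_{q_{k-1}}(\theta+a_{k+1}\delta_k)\;A_{q_k}(\theta+(a_{k+1}-1)\delta_k)\cdots A_{q_k}(\theta), \tag{6}$$

where the first factor is omitted for $k=0$. If $\theta\in I_{k+1}$, every argument in (6) lies in $I_k$.

**Interpolation.** Let $m_k=\max_{\mathbb T}\|A_{q_k}\|$. Proposition 5 gives a polynomially bounded $\Omega$ such that

$$\min_{\mathbb T}\|A_{q_k}\|\ge e^{-\Omega}m_k\qquad(k\le r). \tag{7}$$

Let $D\geq1$ bound the degree of $A$. Bernstein's inequality bounds the $d$-th derivative of $A_{q_k}$ by $(2\pi q_kD)^dm_k$. For $d\ge300D$, interpolation at the $d$ Chebyshev nodes of $I_k$ therefore has error at most

$$C(16\pi D)^dm_k/d!\le C2^{-d}m_k.$$

Errors in the node values are amplified by at most $Cd$. By the bound on the first derivative, the nodes may be replaced for evaluation by nearby rational points of $I_k$ of polynomial length.

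**Recursion.** Put $\Gamma=CdNe^{2K+\Omega}$ and $\gamma_k=\Gamma^{k+1}2^{-d}$. Since $r=O(\log2N)$, a polynomially large $d$ makes $\gamma_{r+1}$ smaller than any prescribed $2^{-\mathrm{poly}}$. We construct integers $e_k$ and polynomials $P_k$ of degree less than $d$ such that $2^{e_k}P_k$ approximates $A_{q_k}$ to relative error $\gamma_k$ throughout $I_k$.

For $k=0$, interpolate $A$. For the inductive step, take a node $\theta$ of $I_{k+1}$ and substitute the stored approximations into (6). By Lemma 4, the resulting factors have loss at most $K+1$, and their product has relative error at most $2Ne^{2K}\gamma_k$. Proposition 8 applies to $B(t)=P_k(\theta+t\delta_k)$. It yields $A_{q_{k+1}}(\theta)$ to relative error $4Ne^{2K}\gamma_k$ in polynomial time.

Interpolate these values. By (7), the relative error on $I_{k+1}$ is at most $\frac12\Gamma\gamma_k$. Choose $2^{e_{k+1}}$ comparable to the norm of one node value, and round the coefficients of $P_{k+1}$. By (7), a fixed polynomial number of bits keeps the total relative error below $\gamma_{k+1}$. So the size of the stored data does not grow with $k$.

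**Conclusion.** Write $N=bq_r+N'$ with $0\le N'<q_r$. Then $N'<N/2$ and $b|\delta_r|\le1/q_r$. One more use of Proposition 8 computes

$$A_{bq_r}(\theta_0)=A_{q_r}(\theta_0+(b-1)\delta_r)\cdots A_{q_r}(\theta_0).$$

Repeat the procedure for $A_{N'}(\theta_0+bq_r\alpha)$. After $O(\log2N)$ rounds, multiply the results and apply Lemma 4. ∎

## 5. Proof of Theorem 1

In case (L), reduce $\alpha$ modulo $1$. Choose an integer

$$R\ge2+|E|+|\alpha|+20\sum_k(1+|k|)\big(\|\hat V_k\|+\|\hat W_k\|\big)$$

comparable to the right side, omitting $W$ in case (C). Then $\log R$ is polynomially bounded in (L), and $R$ itself is polynomially bounded in (C). Also $H_\theta\ge-R$ and $\|H_\theta-H_{\theta'}\|\le R|\theta-\theta'|$.

Throughout, $|z|\le10R$, $\eta=\operatorname{Im}z>0$ and $Z=R(1+1/\eta)$. The key point is that the loss depends only logarithmically on $\eta$.

### 5.1 Stability for (L)

Define

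$$T=\begin{pmatrix}W^{-1}&0\\0&W^*\end{pmatrix}\begin{pmatrix}z-V&-I\\I&0\end{pmatrix},\qquad A=\det W\cdot\textstyle\bigwedge^mT.$$

By Jacobi's identity for complementary minors, the entries of $A$ are polynomials in $z$ and the entries of $V,W,W^*$. So $A$ is a trigonometric polynomial, defined also where $W$ is singular. Take $e_1\wedge\dots\wedge e_m$ as the first basis vector. We claim that

$$(A_N)_{11}=\det(z-H_\theta^N),\qquad|(A_N)_{11}|\le\|A_N\|\le Z^C|(A_N)_{11}|. \tag{8}$$

Write $W_j,V_j$ for the coefficients at site $j$. By continuity we may assume that all $W_j$ are invertible. For a solution of $H_\theta\psi=z\psi$, put $\phi_j=W_{j-1}^*\psi_{j-1}$. The product of $N$ matrices $T$, with blocks $T_{ik}$, maps $(\psi_0,\phi_0)$ to $(\psi_N,\phi_N)$.

If $\phi_0=0$, then $\psi_{j+1}=W_j^{-1}S_j\psi_j$, where the $S_j$ are the successive Schur complements of $z-H_\theta^N$. This proves the identity in (8).

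Solving on $\{0,\dots,N-1\}$ with the resolvent expresses $(\psi_0,\phi_N)$ in terms of $(\phi_0,\psi_N)$ by a matrix of norm at most $CR^2/\eta$. Up to sign, its blocks are

$$T_{11}^{-1},\qquad T_{11}^{-1}T_{12},\qquad T_{21}T_{11}^{-1},\qquad T'=T_{22}-T_{21}T_{11}^{-1}T_{12}.$$

Apply $\bigwedge^m$ to the factorization

$$(T_{ik})=\begin{pmatrix}I&0\\T_{21}T_{11}^{-1}&I\end{pmatrix}\begin{pmatrix}T_{11}&0\\0&T'\end{pmatrix}\begin{pmatrix}I&T_{11}^{-1}T_{12}\\0&I\end{pmatrix}.$$

The outer factors contribute at most $Z^C$. Since $\|\bigwedge^{m-k}T_{11}\|=|\det T_{11}|\,\|\bigwedge^kT_{11}^{-1}\|$, the middle factor contributes at most $Z^C|\det T_{11}|$. This proves (8).

Cutting one bond of $H^N_\theta$ is a self-adjoint perturbation of rank at most $2m$ and norm at most $R$. It changes $|\det(z-H_\theta^N)|$ by a factor between $(1+R/\eta)^{-2m}$ and $(1+R/\eta)^{2m}$. Also $\eta^m\le\|A\|\le Z^C$. With (8), this shows that $(\alpha,A)$ is $(K,N)$-stable for all $N$ and $\alpha$, with $K=C\log Z$.

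### 5.2 Stability for (C)

Let $A(\theta)$ be the transfer matrix over $[0,1]$ for $H_\theta u=zu$, acting on $v=(u,u')$. The form $\mathcal Q(v)=-\operatorname{Im}(\bar uu')$ satisfies $\frac d{dx}\mathcal Q=\eta|u|^2$.

Gronwall's inequality and the bound $\int_0^1|u'|^2\le C\int_0^1(|u|^2+|u''|^2)$ give $\int_0^1|u|^2\ge e^{-CR}\|v(1)\|^2$. Hence

$$\mathcal Q(Av)\ge\mathcal Q(v)+2\rho\|Av\|^2,\qquad\rho=\eta e^{-CR}\le\tfrac14.$$

Call $v\ne0$ *good* if $\mathcal Q(v)\ge2\rho\|v\|^2$. The vector $v_0=(1,-i)$ is good, and $A$ maps good vectors to good vectors.

Let $v$ be good and $\|w\|\le\rho\|v\|$. Then $\mathcal Q(v+w)>0$, so $\mathcal Q(A_b(v+w))>0$, and neither coordinate of $A_b(v+w)$ vanishes. Since this holds for all such $w$, each row $\ell$ of $A_b$ satisfies $|\ell v|\ge\rho\|\ell\|\|v\|$. Thus $\|A_bv\|\ge\rho\|A_b\|\|v\|$. Applying this to $v_0$ and to $A_av_0$ gives

$$\|A_{a+b}(\theta)\|\ge\rho^2\|A_b(\theta+a\alpha)\|\,\|A_a(\theta)\|.$$

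Also $\|A^{\pm1}\|\le e^{CR}$. So stability holds for all $N$, with $K=C(R+\log Z)$.

For rational $\alpha$ and $z$, one can approximate $A$ within any $2^{-\mathrm{poly}}$ by a rational trigonometric polynomial, in polynomial time. To do so, replace each exponential in $x$ by a Taylor polynomial with rounded coefficients. Then truncate the Peano–Baker series, whose $k$-th term is at most $(CR)^k/k!$. The remaining integrands are polynomials in $x$ and $e^{\pm2\pi i\theta}$, and are integrated exactly.

### 5.3 The Lyapunov exponent

Put $L_N=N^{-1}\int u_N$ and $L(z)=\lim L_N$. Stability gives $L_N-K/N\le L\le L_N$. We show that $L(z)$, for rational $z$, can be computed within $2^{-n}$ in polynomial time.

Let $N_0=\lceil2^{n+3}(K+1)\rceil$. Choose a power $q$ of $2$ with $q\ge e^{CK}N_0^2$, and $\alpha'=p/q$ with $p$ odd and $|\alpha-\alpha'|\le2/q$. Let primes denote the objects for frequency $\alpha'$. The first $N_0$ factors of the two cocycles differ by relative error at most $e^{C'K}N_0/q$. For $C$ large, Lemma 4 gives $|L_{N_0}-L'_{N_0}|\le1/N_0$, and hence $|L-L'|\le(K+1)/N_0$.

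Approximate $A'$ to relative error $e^{-2K}/(16q)$ by a rational trigonometric polynomial $\tilde A$. By Lemma 4, $(\alpha',\tilde A)$ is $(K+1,2q)$-stable and $|\tilde u_q-u_q'|\le1$. Proposition 5 then gives

$$|\tilde u_q(0)/q-L'|\le\operatorname{poly}(\log q,K,\text{input size})/q.$$

A polynomially large $\log q$ makes this at most $2^{-n-2}$. Finally, Theorem 3 computes $\tilde u_q(0)$.

### 5.4 Proof of (b) and (c)

Let $S(z)=\int(x-z)^{-1}d\nu(x)$. The Thouless formula states that

$$\partial_{\operatorname{Re}z}L=-\operatorname{Re}S,\qquad\partial_{\operatorname{Im}z}L=\operatorname{Im}S. \tag{9}$$

In case (L), the eigenvalue counting measures of $H_\theta^N$, averaged in $\theta$ and divided by $N$, converge to $\nu$ in moments. So (8) gives $L(z)=\int\log|x-z|\,d\nu(x)$, and (9) follows.

In case (C) we use a theorem of Johnson and Moser [17]. For a real almost periodic potential, there is a holomorphic function $w$ on the upper half-plane such that $-\operatorname{Re}w$ is the Lyapunov exponent and $w'$ is the mean of the diagonal Green function. Averaging over $\theta$ gives (9).

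The measure $\nu$ is supported in $[-R,\infty)$, and

$$\int\frac{d\nu(x)}{x+R+1}\le\mu.$$

In (L) we can take $\mu=m$. In (C) we can take $\mu=\frac12$, because $(H_\theta+R+1)^{-1}\le(1-d^2/dx^2)^{-1}$. Hence $|S|\le C\mu R/\eta$ and $|S'|\le C\mu R/\eta^2$. By (9), difference quotients of $L$ with exponentially small steps compute $S(z)$ to any polynomial number of bits, for $\eta\ge2^{-\mathrm{poly}}$.

We prove (b) at any energy $E'$ with $|E'|\le3R$. If $E'\le-R-1$, output $0$. Otherwise consider

$$y=\frac1\pi\operatorname{Im}\int_{-R-1+i\eta}^{E'+i\eta}S(z)\,dz=\int\varphi\,d\nu,\qquad\varphi(x)=\frac1\pi\int_{-R-1}^{E'}\frac{\eta\,dt}{(x-t)^2+\eta^2}.$$

We have $0\le\varphi\le1$. For $x\ge-R$ with $|x-E'|\ge\varepsilon$,

$$|\varphi(x)-1_{x\le E'}|\le\frac{CR\eta}{\varepsilon\,(x+R+1)}.$$

Take $\eta=c\varepsilon^2/(\mu R)$. Then $y$ satisfies (b) with $\varepsilon/2$ to spare.

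To compute $y$, deform the path so that it goes up to height $R$, across, and down. Cut it into $O(\log(R/\eta))$ segments, each shorter than a tenth of its distance from the real axis. On each segment, Chebyshev interpolation of $S$ converges geometrically. So polynomially many values of $S$ suffice. This proves (b).

For (c), first replace $\alpha,\theta$ by rationals within $c\varepsilon/(RN)$. Repeat the argument with the eigenvalue counting measure of $H_\theta^N$ in place of $\nu$, with $\mu=mN$, and with $\log|\det(z-H_\theta^N)|$ in place of $L$. This function is computable by (8) and Theorem 3. For $\varepsilon<\frac12$, the inequality $y\ge j-\frac12$ implies $\lambda_j\le E'+\varepsilon$, and its failure implies $\lambda_j>E'-\varepsilon$. Bisection finds $\lambda_j$ within $O(\varepsilon)$. Decreasing $\varepsilon$ by a constant factor proves (c).

### 5.5 Proof of (a)

We need a lower bound on the density of states near the spectrum:

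$$\nu([\lambda-\varepsilon,\lambda+\varepsilon])\ge c\,\varepsilon^2/R^2\qquad(\lambda\in\Sigma,\ |\lambda|\le2R). \tag{10}$$

Choose $\theta_0$ and a unit vector $\phi$ with $\|(H_{\theta_0}-\lambda)\phi\|\le\varepsilon/8$. Take a smooth partition $\sum_k\chi_k^2=1$ at scale $\ell=\lceil CR/\varepsilon\rceil$, with each $\chi_k$ supported in $\ell$ consecutive sites or unit intervals. Then

$$\sum_k\|[H_{\theta_0},\chi_k]\phi\|^2\le C'R^2/\ell^2.$$

In case (C) this uses $\|\phi'\|^2\le C'R$. For $C$ large, some normalized $\psi=\chi_k\phi/\|\chi_k\phi\|$ therefore has $\|(H_{\theta_0}-\lambda)\psi\|\le\varepsilon/4$.

For $|\theta-\theta_0|\le\varepsilon/(4R)$ we get $\|(H_\theta-\lambda)\psi\|\le\varepsilon/2$. So $\langle\psi,1_{[\lambda-\varepsilon,\lambda+\varepsilon]}(H_\theta)\psi\rangle\ge\frac34$. Take the trace over the $\ell$ cells and integrate in $\theta$. This gives $\ell\,\nu([\lambda-\varepsilon,\lambda+\varepsilon])\ge3\varepsilon/(8R)$, which proves (10).

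Note that $\operatorname{dist}(E,\Sigma)\le R$. Choose a power $\varepsilon'<\varepsilon$ of $2$, comparable to $\varepsilon^2/R^2$, such that $5\varepsilon'$ is at most the right side of (10). For $0\le t\le R$, let $y_\pm$ be the outputs of (b) at $E\pm(t+2\varepsilon)$ with tolerance $\varepsilon'$.

* If $\operatorname{dist}(E,\Sigma)\le t$, then $y_+-y_-\ge3\varepsilon'$.
* If $\operatorname{dist}(E,\Sigma)>t+3\varepsilon$, then $y_+-y_-\le2\varepsilon'$.

Bisection in $t$ finds the distance within $O(\varepsilon)$, which suffices.

### 5.6 Proof of (d)

Put $z=E+i\varepsilon$. Let $\psi=(H_\theta-z)^{-1}e$, where $e$ is a unit vector at site $0$. The commutator of $H_\theta$ with the position operator has norm at most $R$, so $\|(j\psi_j)_j\|\le R/\varepsilon^2$. Hence replacing $H_\theta$ by its restriction $H'$ to $[-N,N]$ changes the required block by at most $CR^2/(\varepsilon^3N)$. Take $N=\lceil C'R^2\varepsilon^{-4}\rceil$ with $C'$ large, and replace $\alpha,\theta$ by sufficiently close rationals.

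For coordinate vectors $e_a,e_b$ at site $0$,

$$\frac{\det(z-H'-e_ae_b^*)}{\det(z-H')}=1+e_b^*(H'-z)^{-1}e_a.$$

The identity in (8) is polynomial in the entries of the $V_j$, so it also holds for non-Hermitian $V_j$. Both determinants are therefore $(1,1)$ entries of products $A_N(\theta+\alpha)\,A^\sharp\,A_N(\theta-N\alpha)$, with an explicit middle factor of norm at most $Z^C$. By stability and (8), the product of the norms of the outer factors is at most $Z^C|\det(z-H')|$. So Theorem 3 computes the ratio to the required accuracy. ∎

## 6. Proof of Theorem 2

Manders and Adleman [18] proved that the following problem is NP-complete: given positive integers $a,b,c$, is there an integer $x$ with $0<x<c$ and $x^2\equiv a\pmod b$? We may assume $c\ge2$. In this section $c$ denotes this integer.

We build a chain with strong and weak potential wells. A strong and a weak well can lie within tunnelling distance of each other exactly when the congruence has a solution.

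### 6.1 Rescaling the orbit

The integer matrix

$$\mathsf M=\begin{pmatrix}1&1&1\\2&1&1\\2&2&1\end{pmatrix}$$

has determinant $1$. It has the eigenvector $(1,\alpha_1,\alpha_2)$, with eigenvalue $\xi=1+\alpha_1+\alpha_2$. Its other eigenvalues are nonreal, of modulus $\xi^{-1/2}$. The map $(j,k)\mapsto j\alpha-k$ from $\mathbb R^3$ to $\mathbb R^2$ therefore intertwines $\mathsf M$ with a matrix $\mathsf S$ that is conjugate to $\xi^{-1/2}$ times a rotation.

Put $h=a+b+c$. Let $Q=\xi^r$ be the least power of $\xi$ exceeding $h^{C_0}$, where $C_0$ is a large absolute constant. The notation $O^*(\cdot)$ hides factors $(h\log Q)^C$, with $C$ independent of $C_0$. For large $C_0$, each such factor below is at most $Q^{1/100}$.

Every $(j,k)\in\mathbb Z^3$ equals $\mathsf M^r(z,-x,-y)$ for unique integers $x,y,z$. Then

$$j\alpha-k=\mathsf S^rw,\qquad w=(x+z\alpha_1,\ y+z\alpha_2),\qquad j=Qz+O(Q|w|). \tag{11}$$

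For $\theta\in(-\frac12,\frac12)^2$ define

$$\Phi(\theta)=(X,Y)=\pi^{-1}\mathsf S^{-r}(\tan\pi\theta_1,\tan\pi\theta_2).$$

Since $|\mathsf S^rw|\asymp Q^{-1/2}|w|$, we have

$$|\mathsf S^{-r}\theta|\le C|\Phi(\theta)|,\qquad\Phi(\mathsf S^rw)=w+O^*(Q^{-1})\quad\text{if }w=O^*(1). \tag{12}$$

### 6.2 The operator

Define

$$F=X^2-bY-a,\qquad G=F^2+Q^{-2}\big(X-\tfrac12\big)\big(X-c+\tfrac12\big),$$

$$p_1=1+Q^8|\Phi|^{16},\qquad p_2=1+Q^{10}G^2,\qquad\omega=(\cos\pi\theta_1\cos\pi\theta_2)^8,$$

$$\kappa=(Qh^2\log Q)^{-1},\qquad\beta=\kappa/12,\qquad g=\frac{2\sinh\kappa}{1+\beta/4}.$$

The matrix

$$V=\begin{pmatrix}2&\sqrt g\,\omega&\sqrt{g\beta}\,\omega\\\sqrt g\,\omega&\omega^2p_1&0\\\sqrt{g\beta}\,\omega&0&\omega^2p_2\end{pmatrix}$$

extends to a trigonometric polynomial on $\mathbb T^2$ of degree at most $8$ in each variable.

For $\tau>0$ let $E_\tau=2-2\cosh\tau<0$. Eliminating the second and third components of $H_\theta-E_\tau$ leaves the positive discrete Laplacian minus $E_\tau+gU$, where

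$$U=U_1+\beta U_2,\qquad U_i=\frac{\omega^2}{\omega^2p_i+|E_\tau|}\le\frac1{p_i}\le1,$$

and $U_i=0$ where $\omega=0$. The free Green function at $E_\tau$ is $e^{-\tau|i-j|}/(2\sinh\tau)$. Let $\theta^{(j)}\in[-\frac12,\frac12)^2$ represent $\theta+j\alpha$. The Birman–Schwinger principle gives

$$H_\theta\ge E_\tau\iff g\|\mathcal K\|\le2\sinh\tau,\qquad\mathcal K_{ij}=\sqrt{U(\theta^{(i)})}\,e^{-\tau|i-j|}\sqrt{U(\theta^{(j)})}, \tag{13}$$

where $\|\mathcal K\|$ is the operator norm on $\ell^2(\mathbb Z)$.

### 6.3 If there is no solution, then $\min\Sigma\ge E_\kappa$

Take $\tau=\kappa$, fix $\theta$, and put $\ell=10\kappa^{-1}\log Q=O^*(Q)$. Call a site $j$ *strong* if $U_1(\theta^{(j)})>Q^{-4}$, and *weak* if $U_2(\theta^{(j)})>Q^{-4}$.

At a strong site, $|\Phi|<Q^{-1/4}$. At a weak site, $|G|<Q^{-3}$, so $\frac13<X<c-\frac13$ and $|F|\le h/Q$. In both cases $\Phi=O^*(1)$.

Let $j_0$ be strong, and let $j$ be strong or weak with $|j-j_0|\le2\ell$. Apply (11) to $\theta^{(j)}-\theta^{(j_0)}=(j-j_0)\alpha-k$. Together with (12), it gives integers $x,y,z=O^*(1)$ such that

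$$\Phi(\theta^{(j)})=(x+z\alpha_1,\ y+z\alpha_2)+O(Q^{-1/4}).$$

An element of $\mathbb Z[\alpha_1]$ with coefficients $O^*(1)$ and modulus $O^*(Q^{-1/4})$ must vanish, because its field norm is an integer of modulus less than $1$.

If $j$ is strong, it follows that $x=y=z=0$, so $j=j_0$. If $j$ is weak, it follows that

$$(x+z\alpha_1)^2-b(y+z\alpha_2)-a=(x^2-by-a)+2xz\,\alpha_1+z(z-b)\,\alpha_2=0.$$

All three coefficients vanish, so $z=0$ or $z=b$. If $z=0$, then $x$ is a solution with $0<x<c$. If $z=b$, then $x=0$, $b\mid a$ and $b<b\alpha_1<c$, so $b$ is a solution. Both are excluded by assumption. So within $2\ell$ of a strong site there is no weak site and no other strong site.

By Schur's test,

$$\|\mathcal K\|\le\sup_i\sum_je^{-\kappa|i-j|}U(\theta^{(j)}).$$

We have $\sum_je^{-\kappa|j|}\le3/\kappa$, and the sites with $|i-j|>\ell$ contribute $O(Q^{-10}/\kappa)$. If no strong site lies within $\ell$ of $i$, the sum is at most $\frac14+O(Q^{-4}/\kappa)$. Otherwise it is at most $1+O(Q^{-4}/\kappa)$. Since $Q^{-4}\ll\kappa^2$, we get $\|\mathcal K\|\le1+\beta/4$. Now (13) gives $H_\theta\ge E_\kappa$.

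### 6.4 If there is a solution, then $\min\Sigma<E_\tau$ for $\tau=\kappa(1+\beta/8)$

Let $x^2-by=a$ with $0<x<c$, and put $(j,k)=\mathsf M^r(0,-x,-y)$. Then $|j|\le CQh^2$, so $e^{-2\tau|j|}\ge\frac34$. Also $j\ne0$, since otherwise $\mathsf S^r(x,y)$ would be a nonzero integer vector of length less than $1$.

Take $\theta=\mathsf S^r(0,t)$ with $|t|\le Q^{-3/4}$. By (11) and (12), at the point $\theta^{(j)}$ we have

$$X=x+O^*(Q^{-1}),\qquad F=-bt+O^*(Q^{-1}).$$

At the two endpoints $t=\pm Q^{-3/4}$, $F$ has opposite signs and $G>0$. Where $F=0$ we have $G<0$. So some $t$ gives $G(\theta^{(j)})=0$.

For this $t$ we have $p_2(\theta^{(j)})=1$ and $p_1(\theta^{(0)})\le1+CQ^{-4}$. Moreover $\omega^2\ge\frac12$ at both points, and $|E_\tau|\le C\kappa^2$. Hence

$$U(\theta^{(0)})\ge1-C\kappa^2,\qquad U(\theta^{(j)})\ge\beta(1-C\kappa^2).$$

The principal submatrix of $\mathcal K$ on $\{0,j\}$ dominates $vv^T$, where $v=\big(U(\theta^{(0)})^{1/2},\ e^{-\tau|j|}U(\theta^{(j)})^{1/2}\big)$. So

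$$\|\mathcal K\|\ge(1-C\kappa^2)(1+3\beta/4)\ge1+\beta/2.$$

On the other hand, $2\sinh\tau/g\le(1+\beta/7)(1+\beta/4)<1+\beta/2$. By (13), $\min\Sigma<E_\tau$.

### 6.5 Conclusion

The two cases are separated by $E_\kappa-E_\tau\ge\kappa^3/48$, and $\log(1/\kappa)=O(\log h)$. The coefficients of $V$ have modulus at most $Q^C$. In polynomial time they can be rounded to rationals, keeping $V$ Hermitian, so that $H_\theta$ changes by at most $\kappa^3/1000$. An approximation of $\min\Sigma$ within $\kappa^3/1000$ then decides whether the congruence has a solution. ∎
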